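\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=1.28in,top=.8in,right=1.28in,bottom=.8in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title[$u$-invariant and diagonal forms]
{A short proof that function fields of curves over complete dyadic fields
have bounded $u$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a function field in one variable over a complete discretely valued
field of characteristic $0$ whose residue field $\kappa$ has characteristic $2$.
Parimala and Suresh showed that $u(F)$ is bounded in terms of
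$[\kappa:\kappa^2]$. We give a short proof, which yields the bound
$u(F)\leq 8[\kappa:\kappa^2]$ that they conjectured. Besides the local-global
principle for isotropy, it uses only Hensel's lemma and linear algebra.
\end{abstract}

\maketitle

Let $F$ be a function field in one variable over a complete discretely valued
field $K$, and let $\kappa$ be the residue field of $K$. We are concerned with
$u(F)$, the supremum of the dimensions of anisotropic quadratic forms over $F$.
When char$(\kappa)\neq 2$, patching bounds $u(F)$ by means of the
$u$-invariants of finite extensions of $\kappa$ and of $\kappa(t)$
(Harbater-Hartmann-Krashen \cite{hhk1}). When $K$ is a $p$-adic field,
$u(F)=8$; this is due to Parimala and Suresh (\cite{ps1}) for odd $p$, and to
Heath-Brown and Leep (\cite{hb}, \cite{leep}) for all $p$.

Now let char$(K)=0$ and char$(\kappa)=2$. In (\cite{ps2}), Parimala and Suresh
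conjectured that $u(F)\leq 8[\kappa:\kappa^2]$ and settled the case of perfect
$\kappa$. In (\cite[Theorem 1]{ps3}) they showed that if $[\kappa:\kappa^2]$ is
finite, then $u(F)$ is at most an unspecified integer depending only on
$[\kappa:\kappa^2]$. We give a short proof of that theorem, with the conjectured
value for the integer (\ref{main}).

\begin{theoremintro}
Let $K$ be a complete discretely valued field of characteristic $0$ whose
residue field $\kappa$ has characteristic $2$, with $[\kappa:\kappa^2]$ finite.
Then every finite extension $F$ of $K(t)$ satisfies
$$u(F)\leq 8[\kappa:\kappa^2].$$
\end{theoremintro}

The bound is attained for each possible value of $[\kappa:\kappa^2]$
(\ref{sharp}).

The proof in (\cite{ps3}) first splits any finite set of $2$-torsion Brauer
classes by an extension of bounded degree, using patching and results that rest
on Kato's filtration of the Brauer group. It then reaches quadratic forms
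through Krashen's bounds on symbol length, the Gabber-Orgogozo bound on
cohomological dimension and the Milnor conjectures. Of these tools we keep only
patching, in the form of Mehmeti's local-global principle (\ref{lgp}). The
results of (\cite{ps3}) on Brauer groups are neither used nor reproved.

The closest earlier work is that of Becher, Daans and Mehmeti (\cite{bdm}). They
apply the same local-global principle, together with results of Elomary and
Tignol (\cite{et}), to recover the case of perfect $\kappa$. As they point out,
the problem in residue characteristic $2$ lies in the completions of $F$, which
need not be discretely valued. Our contribution is an elementary bound for these
completions (\ref{local}), which needs no information about their value groups
or residue fields.

Our model is the inequality $u(k)\leq 2[k:k^2]$ for a field $k$ of
characteristic $2$ (cf.\ \cite[Corollary 1]{mmw}). Over $k$, a form of dimension
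$2s-1$ has a diagonal subform of dimension $s$, and this subform has a
nontrivial zero once $s>[k:k^2]$. Over a completion of $F$ we replace zeros by
approximate zeros, measured by the ratio
$$\Big|\sum_i a_ix_i^2\Big| \ \Big/\ \max_i|a_ix_i^2| .$$
An anisotropic form of dimension $2s-1$ has diagonal subforms of dimension $s$
on which this ratio is everywhere as close to $1$ as we please (\ref{lower}). If
$s>4[\kappa:\kappa^2]$, a count of coefficients in the manner of Tsen and Lang
(\cite{lang}) gives a vector at which the ratio is at most $|\pi|$, where $\pi$
is a parameter of $K$ (\ref{upper}). Comparing the two statements gives the
bound.

\section{Completions and norms}

This section contains the local-global principle and a standard lemma on normed
spaces. All absolute values are real valued, non-archimedean and nontrivial,
although their restrictions to subfields may be trivial.

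\begin{theorem}[{Mehmeti \cite[Corollary 3.19]{meh}}]
\label{lgp}
Let $K$ be a field complete for an absolute value, with char$(K)\neq 2$, and let
$F$ be a finite extension of $K(t)$. Let $q$ be a quadratic form over $F$ of
dimension at least $3$. Suppose that $q$ is isotropic over the completion $F_v$
for every absolute value $v$ of $F$ which either extends that of $K$ or is
trivial on $K$. Then $q$ is isotropic over $F$.
\end{theorem}

This is a general patching statement, with no hypothesis on the residue field.
It is the counterpart for valuations of (\cite[Theorem 4.2]{hhk1}); the two
forms of patching are compared in (\cite[\S 4]{meh}) and (\cite{hhkp}).

Let $L$ be a field complete for an absolute value and $V$ a finite dimensional
$L$-vector space. A {\it norm} on $V$ is a function
$\|\cdot\|:V\to\mathbb{R}_{\geq 0}$, vanishing only at $0$, with
$\|ax\|=|a|\,\|x\|$ and $\|x+y\|\leq\max(\|x\|,\|y\|)$ for $a\in L$ and
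$x,y\in V$. Since $L$ is complete, all norms on $V$ are equivalent, and so all
subspaces are closed. A basis $(e_j)$ is called a {\it splitting basis} if
$\|\sum_j y_je_j\|=\max_j\|y_je_j\|$ for all $y_j\in L$.

\begin{lemma}
\label{riesz}
Let $V$ be a finite dimensional normed space over $L$.
\begin{enumerate}
\item Let $H\subset V$ be a hyperplane and $0<\theta<1$. There exists
$e\in V\setminus H$ such that
$$\|ae+h\|\geq\theta\max(\|ae\|,\|h\|)\quad\text{for all } a\in L,\ h\in H.$$
\item If $L$ is discretely valued, then $V$ has a splitting basis.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a coset $C\neq H$ of $H$. As $C$ is closed, $\rho=\inf_{x\in C}\|x\|$ is
positive. Choose $e\in C$ with $\theta\|e\|\leq\rho$. Then
$\|ae+h\|\geq|a|\rho\geq\theta\|ae\|$, and hence also
$\theta\|h\|\leq\theta\max(\|ae+h\|,\|ae\|)\leq\|ae+h\|$.

(2) Nonzero vectors whose norms lie in distinct cosets of $|L^*|$ in
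$\mathbb{R}_{>0}$ are linearly independent. So the nonzero values of the norm
lie in finitely many cosets of $|L^*|$ and have no accumulation point in
$\mathbb{R}_{>0}$. Thus the infimum $\rho$ is attained, and (1) holds with
$\theta=1$. Now use induction on $\dim V$.
\end{proof}

\section{Diagonal forms - a lower bound}

Let $L$ be a field complete for an absolute value and $q$ an anisotropic
quadratic form on a finite dimensional $L$-vector space $V$. Put
$b(x,y)=q(x+y)-q(x)-q(y)$. We look for a large diagonal subform of $q$ whose
terms hardly cancel. The first step is a classical observation of Springer
(\cite{springer}, cf.\ \cite{et}).

\begin{lemma}
\label{norm}
The function $\|x\|=|q(x)|^{1/2}$ is a norm on $V$.
\end{lemma}

\begin{proof}
It suffices to show that $|b(x,y)|^2\leq|q(x)q(y)|$. Suppose that this fails for
some $x,y$, and put $\beta=b(x,y)$. Then $x$ and $y$ are linearly independent,
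since otherwise $\beta^2=4q(x)q(y)$. The element $\epsilon=q(x)q(y)/\beta^2$ has
$|\epsilon|<1$, so Hensel's lemma gives $z\in L$ with $z^2+z+\epsilon=0$. Then
$$q\Big(\frac{z\beta}{q(x)}\,x+y\Big)=\frac{\beta^2}{q(x)}(z^2+z+\epsilon)=0,$$
contradicting the anisotropy of $q$.
\end{proof}

\begin{prop}
\label{lower}
Let $s\geq 1$ and $0<\gamma<1$. If $\dim V\geq 2s-1$, then $q$ has a subform
$\langle a_1,\dots,a_s\rangle$, with $a_i\in L^*$, such that
$$\Big|\sum_i a_ix_i^2\Big|\geq\gamma\max_i|a_ix_i^2|
\quad\text{for all } x_1,\dots,x_s\in L.$$
\end{prop}

\begin{proof}
Give $V$ the norm of (\ref{norm}) and fix $0<\theta<1$. We show by induction on
$s$ that there are nonzero $w_1,\dots,w_s\in V$ with $b(w_i,w_j)=0$ for
$i\neq j$ and
$$\Big\|\sum_i x_iw_i\Big\|\geq\theta^{s}\max_i\|x_iw_i\|
\quad\text{for all } x_i\in L.$$
For $s=1$, any nonzero vector will do. For $s>1$, choose a hyperplane $H$ and
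let $w_s$ be the vector $e$ of (\ref{riesz}). The subspace
$\{h\in H: b(h,w_s)=0\}$ has dimension at least $2s-3$, so the induction
hypothesis provides $w_1,\dots,w_{s-1}$ in it. Then
$$\Big\|\sum_{i\leq s} x_iw_i\Big\|\geq
\theta\max\Big(\|x_sw_s\|,\Big\|\sum_{i<s}x_iw_i\Big\|\Big)
\geq\theta^{s}\max_i\|x_iw_i\|,$$
which completes the induction.

Take $\theta=\gamma^{1/(2s)}$ and $a_i=q(w_i)$. The inequality shows that the
$w_i$ are linearly independent. Since $q(\sum x_iw_i)=\sum a_ix_i^2$, squaring
it gives the proposition.
\end{proof}

\section{Diagonal forms - an upper bound}

From now on $K$ and $\kappa$ are as in Theorem 1, $\pi$ is a parameter of $K$
and $d=[\kappa:\kappa^2]$. Since char$(\kappa)=2$, we have $|2|\leq|\pi|<1$. We
first find approximate zeros of systems of diagonal forms over $K$, and then of
a single diagonal form over a completed function field.

\begin{lemma}
\label{system}
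Let $c_{jk}\in K$ for $1\leq j\leq N$ and $1\leq k\leq r$. If $N>2dr$, then
there exist $y_1,\dots,y_N\in K$, not all zero, such that
$$\Big|\sum_j c_{jk}y_j^2\Big|\leq|\pi|\max_j|c_{jk}y_j^2|
\quad\text{for every } k.$$
\end{lemma}

\begin{proof}
Let $T$ be a variable. For $c=w\pi^m\in K^*$ with $w$ a unit, put
$\ini(c)=\overline{w}\,T^m\in\kappa(T)$, and put $\ini(0)=0$. This map is
multiplicative. The space $\kappa(T)^r$ has dimension $2dr$ over the field
$\kappa^2(T^2)$ of squares of $\kappa(T)$. Hence there are
$z_1,\dots,z_N\in\kappa(T)$, not all zero, with
\begin{equation}
\label{relation}
\sum_j\ini(c_{jk})z_j^2=0\quad\text{for every } k.
\end{equation}
Clearing denominators, we may take $z_j\in\kappa[T]$. Choose $y_j\in K$ such
that $\ini(y_j)$ is the term of lowest degree of $z_j$, with $y_j=0$ if $z_j=0$.
Then $\ini(c_{jk}y_j^2)$ is the term of lowest degree of $\ini(c_{jk})z_j^2$.

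Fix $k$. We may assume that some $c_{jk}y_j^2$ is nonzero, and write
$\max_j|c_{jk}y_j^2|=|\pi|^m$. The residue class of $\pi^{-m}\sum_jc_{jk}y_j^2$
is the coefficient of $T^m$ on the left side of (\ref{relation}). It is
therefore zero, which is the required inequality.
\end{proof}

\begin{prop}
\label{upper}
Let $E$ be a finitely generated extension of $K$ of transcendence degree
$n\leq 1$, and $L$ its completion for an absolute value extending that of $K$.
Let $a_1,\dots,a_s\in L^*$ with $s>2^{n+1}d$. Then there exist
$x_1,\dots,x_s\in E$, not all zero, such that
$$\Big|\sum_i a_ix_i^2\Big|\leq|\pi|\max_i|a_ix_i^2|.$$
\end{prop}

\begin{proof}
If each $a_i$ is changed by an element of absolute value at most $|\pi a_i|$,
then the right side is unchanged, and $\sum a_ix_i^2$ changes by an element of
absolute value at most the right side. As $E$ is dense in $L$, we may thus
assume that $a_i\in E^*$.

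We claim that there are finite dimensional $K$-subspaces $U,W$ of $E$ with
\begin{equation}
\label{spaces}
a_ix^2\in W \text{ for all } x\in U \text{ and all } i,
\qquad s\dim U>2d\dim W.
\end{equation}
If $n=0$, take $U=W=E$. If $n=1$, write $E$ as a finite extension of $K(t)$,
with basis $\omega_1,\dots,\omega_g$. Let $E_m$ be the set of sums
$\sum p_j\omega_j$ with $p_j\in K[t]$ of degree less than $m$, so that
$\dim E_m=gm$. Choose a nonzero $h\in K[t]$ and $m_0\geq 1$ such that all the
products $ha_i\omega_j\omega_l$ lie in $E_{m_0}$. Since $s>4d$, the spaces
$U=E_m$ and $W=h^{-1}E_{2m+m_0}$ satisfy (\ref{spaces}) for large $m$.

The absolute value of $E$ is a norm on the $K$-vector spaces $U$ and $W$. Since
$K$ is complete and discretely valued, (\ref{riesz}) gives splitting bases
$(e_j)$ of $U$ and $(f_k)$ of $W$. Write $a_ie_j^2=\sum_kc_{ijk}f_k$ with
$c_{ijk}\in K$. Then $|c_{ijk}f_k|\leq|a_ie_j^2|$. By (\ref{system}), with
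$N=s\dim U$ and $r=\dim W$, there exist $y_{ij}\in K$, not all zero, such that
$$\Big|\sum_{i,j}c_{ijk}y_{ij}^2\Big|\leq|\pi|\max_{i,j}|c_{ijk}y_{ij}^2|
\quad\text{for every } k.$$
Put $x_i=\sum_jy_{ij}e_j$. These elements are not all zero, and since $(e_j)$ is
a splitting basis,
$$\mu:=\max_i|a_ix_i^2|=\max_{i,j}|a_ie_j^2y_{ij}^2|.$$
We have
$$\sum_ia_ix_i^2=\sum_k\Big(\sum_{i,j}c_{ijk}y_{ij}^2\Big)f_k
+\sum_i\sum_{j<l}2a_i(y_{ij}e_j)(y_{il}e_l).$$
On the right, the $k$-th term of the first sum has absolute value at most
$$|\pi|\max_{i,j}|c_{ijk}f_ky_{ij}^2|\leq|\pi|\mu.$$
Each term of the second sum has absolute value at most $|2|\mu\leq|\pi|\mu$.
Hence $|\sum_ia_ix_i^2|\leq|\pi|\mu$.
\end{proof}

\section{The $u$-invariant}

\begin{theorem}
\label{local}
Let $E$ be a finitely generated extension of $K$ of transcendence degree
$n\leq 1$, and $L$ its completion for an absolute value extending that of $K$.
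Then $u(L)\leq 2^{n+2}d$.
\end{theorem}

\begin{proof}
Let $s=2^{n+1}d+1$ and choose $\gamma$ with $|\pi|<\gamma<1$. Suppose that there
is an anisotropic form over $L$ of dimension at least $2^{n+2}d+1=2s-1$. Let
$a_1,\dots,a_s\in L^*$ be as in (\ref{lower}). By (\ref{upper}), there are
$x_1,\dots,x_s$, not all zero, with
$$\gamma\max_i|a_ix_i^2|\leq\Big|\sum_ia_ix_i^2\Big|\leq|\pi|\max_i|a_ix_i^2|.$$
This contradicts $|\pi|<\gamma$.
\end{proof}

\begin{theorem}
\label{main}
Every finite extension $F$ of $K(t)$ satisfies $u(F)\leq 8d$.
\end{theorem}

\begin{proof}
By (\ref{lgp}), it is enough to show that $u(F_v)\leq 8d$ whenever $v$ extends
the absolute value of $K$ or is trivial on $K$. In the first case this is
(\ref{local}) with $n=1$. In the second case $v$ is discrete and its residue
field $K'$ is a finite extension of $K$. The field $K'$ is complete for the
extension of the absolute value of $K$, so $u(K')\leq 4d$ by (\ref{local}) with
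$n=0$. As char$(K')=0$, Springer's theorem on complete discretely valued fields
(\cite[Ch.\ VI, \S 1]{lam}) gives $u(F_v)=2u(K')\leq 8d$.
\end{proof}

\begin{remark}
\label{sharp}
The usual valuation argument shows that $8d$ cannot be lowered. Let
$\kappa=\mathbb{F}_2(t_1,\dots,t_m)$, so that $d=2^m$. Composing the valuations
given by $t,\pi,t_1,\dots,t_m$, we get a valuation $\nu$ on $K(t)$ with value
group $\Gamma\simeq\mathbb{Z}^{m+2}$ and residue field $\mathbb{F}_2$. The form
$\phi=x^2+xy+y^2$ is anisotropic over $\mathbb{F}_2$, so
$\nu(\phi(x,y))=2\min(\nu(x),\nu(y))\in 2\Gamma$ for $(x,y)\neq(0,0)$. Choose
$c_1,\dots,c_{4d}\in K(t)^*$ whose values represent the classes of
$\Gamma/2\Gamma$. Then $c_1\phi\perp\dots\perp c_{4d}\phi$ is anisotropic, and
$u(K(t))=8d$.
\end{remark}

The restriction to curves comes from (\ref{lgp}). The following has a positive
answer when $\kappa$ is finite (\cite{leep}).

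\begin{question}
Let $F$ be a finitely generated extension of $K$ of transcendence degree
$n\geq 2$. Is $u(F)\leq 2^{n+2}[\kappa:\kappa^2]$?
\end{question}

\end{document}
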